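\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\rn}{{\mathbb R^n}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\TO}{\mathrm{TOP}/\mathrm{O}}
\newcommand{\BT}{\mathrm{BTOP}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Sharp Besov and Triebel--Lizorkin regularity of atlases on topological manifolds and a smoothing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
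\maketitle

\begin{abstract}
For every closed topological manifold $M$ of dimension $n\ge5$ we determine all Sobolev, Besov and Triebel--Lizorkin spaces of smoothness $s>1$ in which the transition maps of a Lipschitz atlas of $M$ can be chosen, limiting cases included. The critical value of $(s-1)p$ is an integer $\kappa(M)$, determined by the first obstruction to smoothing $M$. The finite values which occur are $3$ and the dimensions $j\ge7$ in which exotic spheres exist. We also prove a form of Whitney's smoothing theorem below $C^1$: a closed Lipschitz $n$-manifold with transition maps in $W^{s,p}$, $(s-1)p\ge n-1$, is smoothable. This bound is sharp for infinitely many $n$.
\end{abstract}

\section{Introduction}\label{intro}

Let $M$ be a closed topological manifold of dimension $n$. By Whitney's theorem \cite{Whi}, $M$ is smoothable as soon as it has an atlas with $C^1$ transition maps, and since Kervaire's example \cite{Ker} one knows that such an atlas need not exist. On the other hand, Sullivan \cite{Sul79} proved that for $n\neq4$ there is always an atlas with Lipschitz transition maps. The best regularity of a non-smoothable manifold thus lies between Lipschitz and $C^1$. It can be measured in the Sobolev spaces $W^{s,p}$, the Besov spaces $B^s_{p,q}$ and the Triebel--Lizorkin spaces $F^s_{p,q}$ with $s>1$, which contain functions with discontinuous gradient when $(s-1)p<n$. This regularity also decides which function spaces can be defined on $M$ by means of charts, cf.\ the manifolds considered by Maz'ya and Shaposhnikova \cite{MS}.

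Several criteria for the smoothability of a Lipschitz manifold are known. Shikata \cite{Shi} gave one in terms of small metric distortion. Following a proposal of Sullivan \cite{Sul95}, Heinonen and Keith \cite{HK} characterised the smoothable oriented Lipschitz manifolds by the existence of a cotangent structure with frames in $H^{1,2}$. We refer to \cite{Dir} for recent work on Sullivan's conjecture about Dirac operators. A version of Whitney's theorem for atlases of class $W^{k,q}$ with $k\ge3$ and $q>n/2$, hence within $C^1$, is given in \cite{ACR}. In the direction of existence, Gong \cite{Gon} asked whether, for $n\ne4$, there is some $p\in[1,2)$ such that every Lipschitz $n$-manifold has an atlas of class $W^{2,p}$.

\bigskip

These are parts of one problem: given $M$, find all $s,p,q$ for which $M$ has a Lipschitz atlas with transition maps in $B^s_{p,q}$ or $F^s_{p,q}$. We solve it for all closed manifolds of dimension $n\ge5$. Let $\kappa(M)$ be the supremum of those $m$ for which the stable tangent microbundle of $M$ comes from a vector bundle over every finite $m$-dimensional complex mapped to $M$. Then an atlas of the required kind exists if, and only if,
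\[
(s-1)p<\kappa(M),\qquad\text{or}\qquad (s-1)p=\kappa(M)\ \text{ and the space is } B^s_{p,\infty}.
\]
This is our main result, Theorem~\ref{main}. One atlas serves for all admissible parameters. Corollary~\ref{values} lists the infinitely many critical values $\kappa(M)$. Since always $\kappa(M)\ge3$, Gong's question has a positive answer for closed manifolds. Corollary~\ref{spaces} tells on which manifolds the Sobolev spaces of a given order can be defined. In dimension four we obtain a complete answer only for $(s-1)p>3$ and in part of the limiting case, cf.\ Remark~\ref{four}.

Our second result, Theorem~\ref{whitney}, holds in every dimension $n\ge4$. It says that Whitney's theorem remains true for Lipschitz atlases of class $W^{s,p}$ with $(s-1)p\ge n-1$. This is one unit below the bound $(s-1)p=n$ at which the derivatives of the transition maps have vanishing mean oscillation. Kervaire's manifold shows that $n-1$ cannot be lowered in general.

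The proofs rest on the smoothing theory of Kirby and Siebenmann \cite{KS} and on the deformation theorem of Edwards and Kirby \cite{EK}. Homeomorphisms which are smooth off a subcomplex go back to Munkres \cite{Mun}, and a self-similar model for the Kirby--Siebenmann obstruction is due to Siebenmann \cite{Sie}. Smoothing with bounded geometry appears in \cite{Att,MW}; in \cite{MW} the finiteness of the groups of homotopy spheres is used for PL manifolds much as we use it in Lemma~\ref{local}. Restriction to generic skeleta is familiar from the homotopy theory of Sobolev mappings \cite{Whe,HL}.

Section~\ref{prelim} contains the definitions and the topological results that we quote. In Section~\ref{construction} we build an atlas which is smooth, with scale-invariant bounds, off a set of codimension $\kappa(M)$. In Section~\ref{smoothing} we show that a smaller singular set is impossible, even in a weak measure-theoretic sense. Section~\ref{sharp} translates both results into the language of function spaces.

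\section{Preliminaries}\label{prelim}

Manifolds are Hausdorff, second countable and without boundary, and smooth means $C^\infty$. An \emph{embedding} is a continuous injective map from an open subset of $\rn$ to $\rn$. For a \emph{smooth embedding} we also require an invertible differential. If embeddings $h_\nu$ converge locally uniformly to an embedding $f$, then $h_\nu^{-1}$ is eventually defined on any compact subset of the image of $f$ and converges uniformly to $f^{-1}$ there.

We write $B(x,r)$ for open balls and $B(r)=B(0,r)$. Cubes $Q$ are closed, $\ell(Q)$ is the side length, and $tQ$ is the concentric cube of side $t\ell(Q)$. The $m$-skeleton of a complex $L$ is $L^{(m)}$. A property holds \emph{near} a set if it holds on a neighbourhood of it. For $Z\subset\rn$ we put
\[
\delta_Z(x)=\min\{1,\dist(x,Z)\}.
\]
The letter $c$ denotes positive constants, and $a\sim b$ means $c^{-1}a\le b\le ca$.

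\subsection{Function spaces and atlases}

Let $\Phi$ be a Schwartz function whose Fourier transform equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Put $\Phi_j=2^{jn}\Phi(2^j\cdot)$, $\varphi_0=\Phi$ and $\varphi_j=\Phi_j-\Phi_{j-1}$ for $j\ge1$.

\begin{definition}
Let $s\in\mathbb R$, $0<p<\infty$ and $0<q\le\infty$. The spaces $B^s_{p,q}$ and $F^s_{p,q}$ consist of the tempered distributions $f$ on $\rn$ for which the sequence $(2^{js}\varphi_j*f)_{j\ge0}$ belongs to $\ell_q(L_p)$ and to $L_p(\ell_q)$, respectively.
\end{definition}

\noindent\emph{Convention.} The symbol $A^s_{p,q}$ stands for either space.

\begin{remark}\label{peetre}
For $N>n/\min\{p,q\}$ one obtains equivalent quasi-norms on replacing $\varphi_j*f$ by the Peetre maximal function
\[
\varphi_j^*f(x)=\sup_{y\in\rn}\frac{|\varphi_j*f(y)|}{(1+2^j|x-y|)^N},
\]
see \cite[Theorem~2.3.2]{Tri}. We have $B^s_{p,\infty}\subset A^{t}_{p,q}\subset B^t_{p,\infty}$ for $t<s$. For $1\le p<\infty$ and $s>0$ the Sobolev(--Slobodeckij) space satisfies $B^s_{p,1}\subset W^{s,p}\subset B^s_{p,\infty}$, and the Schwartz functions are dense in it.
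\end{remark}

\begin{definition}
Let $X$ be one of these spaces. A topological atlas is \emph{of class $X$} if every transition map $h:\Omega\to\rn$ is locally Lipschitz and the components of $\zeta h$ belong to $X$ for all $\zeta\in C_c^\infty(\Omega)$.
\end{definition}

The inverse of a transition map is again a transition map, so these maps are locally bi-Lipschitz.

\subsection{Results from smoothing theory}

\begin{theorem}[\cite{Sul79,TV,LV}]\label{sullivan}
Every manifold of dimension $n\ne4$ has a Lipschitz atlas. A closed manifold with a Lipschitz atlas carries a metric in which the charts are locally bi-Lipschitz, and continuous maps from finite polyhedra to it can be approximated by Lipschitz maps.
\end{theorem}

Let $t_X:X\to\BT$ classify the stable tangent microbundle of a manifold $X$. We regard $\BO\to\BT$ as a fibration with fibre $\TO$, and a \emph{lift} is always a lift to $\BO$. Two smooth structures on $X$ which agree near a closed set $E$ are \emph{concordant rel $E$} if they are the ends of a smooth structure on $X\times[0,1]$ that is a product near $E\times[0,1]$.

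\begin{theorem}[{\cite[Essay~I, \S4; Essay~IV, \S\S4, 10; Essay~V, \S5]{KS}, \cite{KM}}]\label{ks}
Let $X$ be a manifold of dimension $n\ge5$ and $E\subset X$ a closed set.
\begin{itemize}
\item[\textup{(i)}] Concordance classes of smooth structures on $X$ correspond bijectively to vertical homotopy classes of lifts of $t_X$. If a smooth structure $\Sigma_0$ is given, the classes rel $E$ of the structures equal to $\Sigma_0$ near $E$ correspond bijectively to the homotopy classes of maps $X\to\TO$ sending a neighbourhood of $E$ to the base point. Both bijections commute with restriction to open sets.
\item[\textup{(ii)}] Let $\Sigma,\Sigma'$ be concordant rel $E$, and let $\ve:X\to(0,\infty)$ be continuous. Then there is a diffeomorphism $(X,\Sigma)\to(X,\Sigma')$ which is the identity near $E$ and moves each point $x$ by less than $\ve(x)$, in a given metric.
\item[\textup{(iii)}] The groups $\pi_j(\TO)$ are finite. They vanish for $j\le6$, except for $\pi_3(\TO)=\mathbb Z/2$. For $j\ge7$ they are the groups $\Theta_j$ of homotopy spheres. The primary obstruction to a lift of $t_X$ is the Kirby--Siebenmann class in $H^4(X;\mathbb Z/2)$, which vanishes if, and only if, $X$ has a PL structure.
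\end{itemize}
\end{theorem}

\begin{theorem}[\cite{EK}]\label{ek}
Let $V\subset\rn$ be open and bounded, $D\subset V$ compact, $C\subset\rn$ closed, and $W$ an open neighbourhood of $C$. To every embedding $g:V\to\rn$ which is close enough to the inclusion and equals the identity on $V\cap W$ one can assign a homeomorphism $H_g$ of $\rn$ with
\[
H_g=g\ \text{ on } D,\qquad H_g=\id\ \text{ on } C\cup(\rn\setminus V).
\]
It depends continuously on $g$, and $H_{\id}=\id$.
\end{theorem}

Indeed, \cite[Theorem~5.1]{EK} deforms $g$, modulo the complement of a compact subset of $V$, to an embedding $g'$ which is the identity on $D\cup(C\cap V)$. One takes $H_g=g\circ g'^{-1}$, extended by the identity. We also need a version whose constants do not depend on the sets.

\begin{lemma}\label{uek}
For each $\ve>0$ there is $\eta=\eta(n,\ve)>0$ with the following property. Let $r>0$, let $C,D\subset\rn$, and let $C_r,D_r$ be their open $r$-neighbourhoods. Let $g:D_r\to\rn$ be an embedding with $|g-\id|<\eta r$ and $g=\id$ on $C_r\cap D_r$. Then there is a homeomorphism $H$ of $\rn$ with $|H-\id|<\ve r$, $H=g$ on $D$, and $H=\id$ on $C$ and outside $D_r$.
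\end{lemma}

\begin{proof}
We may take $r=1$. Consider the grid of cubes of side $1/(10\sqrt n)$, coloured periodically with $5^n$ colours so that the cubes $3Q$ of one colour are disjoint. Let $\mathcal X_m$ consist of the cubes meeting $C$ and of those cubes of the first $m$ colours which meet $D$. Starting from $g_0=g$, we construct embeddings $g_m$ of $D_1$ that equal the identity on $D_1\cap(1+2^{-m})Q'$ for all $Q'\in\mathcal X_m$.

Let $Q$ have colour $m+1$ and meet $D$. Apply Theorem~\ref{ek} to $g_m$ on $\inn 3Q$, with the compact set $2Q$, the closed set $\bigcup(1+2^{-m-1})Q'$ and its neighbourhood $\bigcup\inn(1+2^{-m})Q'$. The unions run over the $Q'\in\mathcal X_m$ for which $2Q'$ meets $3Q$. The resulting homeomorphisms have disjoint supports and combine to a homeomorphism $H_{m+1}$. Put $g_{m+1}=H_{m+1}^{-1}\circ g_m$.

Up to translation only finitely many configurations occur. Hence all $5^n$ steps are possible, with $H_m$ as close to the identity as we wish, if $\eta$ is small. Then $H=H_1\circ\dots\circ H_{5^n}$ has the stated properties.
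\end{proof}

\begin{definition}\label{kappa}
For a closed manifold $M$, let $\kappa(M)$ be the supremum of all integers $m$ such that $t_M\circ u$ lifts for every continuous map $u:L\to M$ from a finite simplicial complex of dimension at most $m$.
\end{definition}

\begin{lemma}\label{kappa-lemma}
Let $M$ be closed and $n\ge5$. If $M$ is smoothable, then $\kappa(M)=\infty$. Otherwise $3\le\kappa(M)\le n-1$ and $\pi_{\kappa(M)}(\TO)\ne0$. Moreover, $\kappa(M)=3$ if, and only if, $M$ has no PL structure.
\end{lemma}

\begin{proof}
The manifold $M$ is homotopy dominated by a finite complex of dimension at most $n$, the nerve of a fine cover. So $\kappa(M)\ge n$ implies that $t_M$ lifts, and $M$ is smoothable by Theorem~\ref{ks}(i). The obstruction to extending a lift over an $(m+1)$-simplex lies in $\pi_m(\TO)$, and a non-zero class in $H^4(M;\mathbb Z/2)$ is detected by a finite $4$-complex. The remaining assertions now follow from Theorem~\ref{ks}(iii).
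\end{proof}

\subsection{Sets of given codimension}

\begin{definition}
Let $E$ be a bounded subset of $\rn$ or of a closed Lipschitz $n$-manifold, and let $0<a\le n$. We write $\codim E\ge a$ if, for all $0<r\le R$, each subset of $E$ of diameter at most $R$ can be covered by $c(R/r)^{n-a}$ balls of radius $r$.
\end{definition}

This property is preserved by bi-Lipschitz maps and by finite unions.

\begin{lemma}\label{skeleton}
Let $Y\subset\rn$ be compact with $\codim Y\ge a$, where $0<a<n$, and let $b\in\{1,\dots,n\}$, $b\ne a$. Then $\rn\setminus Y$ has locally finite triangulations $T$ of arbitrarily small mesh such that every bounded subset $E$ of the closed set $Y\cup T^{(n-b)}$ satisfies $\codim E\ge\min\{a,b\}$.
\end{lemma}

\begin{proof}
Take a dyadic Whitney decomposition of $\rn\setminus Y$, and subdivide its large cubes to a fixed small side length. The minimal open faces of the cubes form a cell decomposition. Coning from their centres, in order of increasing dimension, gives a triangulation $T$ with boundedly many simplices in each cube.

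Consider a subset of $E$ of diameter at most $R$. It meets boundedly many cubes which have maximal side or side larger than $R$, and these require $c(R/r)^{n-b}$ balls. Every other cube, of side $t$, lies within distance $ct$ of $Y$. Hence $Y$ and the cubes with $t<r$ require $c(R/r)^{n-a}$ balls. For $r\le t\le R$ at most $c(R/t)^{n-a}$ cubes of side $t$ occur, and the skeleton in each of them requires $c(t/r)^{n-b}$ balls. Since $a\ne b$, the sum over dyadic $t$ is at most $c(R/r)^{n-\min\{a,b\}}$.
\end{proof}

\begin{remark}\label{dual}
Let $\Pi$ be a subcomplex of $T$. Then $\Pi\setminus T^{(n-b)}$ deformation retracts onto the \emph{dual complex} $\Pi^*$, spanned in the barycentric subdivision by the barycentres of the simplices of dimension larger than $n-b$. We have $\dim\Pi^*\le b-1$. During the deformation every point stays in its closed simplex.
\end{remark}

\section{An atlas with a small singular set}\label{construction}

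In this section $n\ge5$. Theorem~\ref{ks} produces diffeomorphisms but says nothing about their derivatives. We first show how bounds can be obtained, on one cube and then on all Whitney cubes at once.

A family of embeddings is \emph{normal} if each sequence in it has a subsequence converging locally uniformly to an embedding. It is \emph{uniformly smooth} on an open set if its members $h$ are smooth there and $D^\alpha h$, for each $|\alpha|\ge1$, as well as $(Dh)^{-1}$, are bounded there independently of $h$. Write $D_t=[-t,t]^n$.

\begin{lemma}\label{local}
Let $U=\inn D_2$ and let $C\subset U$ be compact. Let $(h_\nu)_{\nu\ge1}$ be a normal sequence of smooth embeddings of $U$ which is uniformly smooth on an open set $W$ with $C\subset W\subset U$. Then there are diffeomorphisms $\theta_\nu$ of $\rn$ such that
\begin{itemize}
\item[\textup{(i)}] $\theta_\nu=\id$ outside $D_1$ and on a fixed neighbourhood of $C$;
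\item[\textup{(ii)}] the sequences $(\theta_\nu)$ and $(\theta_\nu^{-1})$ are uniformly equicontinuous;
\item[\textup{(iii)}] $(h_\nu\circ\theta_\nu)$ is uniformly smooth on a fixed neighbourhood of $C\cup D_{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The closure $\mathcal K$ of the sequence is a compact set of embeddings which is uniformly smooth on $W$. By the Arzel\`a--Ascoli theorem, convergence in $\mathcal K$ implies locally uniform convergence of all derivatives on $W$. By compactness it suffices to treat those $h_\nu$ which lie in a small closed neighbourhood $\mathcal N\subset\mathcal K$ of a given $f\in\mathcal K$.

Fix a compact neighbourhood $C_1\subset W$ of $C$ and a function $\chi\in C_c^\infty(W)$ equal to $1$ near $C_1$. Put
\[
O=\inn C_1\ \cup\ \inn D_{0.6}\ \cup\ (\rn\setminus D_{0.8}).
\]
Choose a union $E\subset O$ of cubes of a fine grid, and $\rho\in(0,0.1)$, with the following property: the $3\rho$-neighbourhoods of $C$, of $D_{1/2}$ and of $\rn\setminus D_1$ lie in $E$, and they lie in the first, the second and the third part of $O$, respectively.

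\emph{Step 1.} For $h\in\mathcal N$ put
\[
a_h=\id+\chi\cdot(h^{-1}\circ f-\id),\qquad h'=h\circ a_h .
\]
If $\mathcal N$ is small, the $a_h$ are diffeomorphisms of $\rn$ which preserve $U$ and are $C^1$-close to the identity. They form a uniformly smooth family and depend continuously on $h$. The embedding $h'$ equals $f$ on a fixed neighbourhood of $C_1$.

Theorem~\ref{ek}, applied to $f^{-1}\circ h'$ on $\inn D_{0.8}$, gives homeomorphisms $H_h$ of $\rn$, continuous in $h\in\mathcal N$, with
\[
H_h=f^{-1}\circ h'\ \text{ on } D_{0.7},\qquad H_h=\id\ \text{ on } C_1\cup(\rn\setminus D_{0.8}).
\]
We shrink $\mathcal N$ so that $a_h$ and $H_h$ move points by less than $\rho$. Then
\begin{equation}\label{Hinv}
H_h^{-1}=h'^{-1}\circ f\quad\text{on } D_{0.6}.
\end{equation}

\emph{Step 2.} Now let $h=h_\nu\in\mathcal N$, so that $h'$ is a smooth embedding. Let $\Sigma_h$ be the smooth structure on $\rn$ with the global chart $H_h^{-1}$. It is the standard structure on $\inn C_1$ and outside $D_{0.8}$. By \eqref{Hinv}, on $\inn D_{0.6}$ it is the structure with the chart $f$. Thus all the $\Sigma_h$ agree on $O$.

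Only finitely many cells of the grid lie outside $E$, and the homotopy groups of $\TO$ are finite. By Theorem~\ref{ks}(i), the $\Sigma_h$ therefore fall into finitely many concordance classes rel $E$. We choose one member of the sequence for each class that occurs.

Let $k$ be the member chosen for the class of $h=h_\nu$. By Theorem~\ref{ks}(ii) there is a diffeomorphism $\Lambda_\nu:(\rn,\Sigma_k)\to(\rn,\Sigma_h)$ with $\Lambda_\nu=\id$ on $E$ and $|\Lambda_\nu-\id|<1/\nu$. Then
\[
b_\nu=H_h^{-1}\circ\Lambda_\nu\circ H_k\qquad\text{and}\qquad\theta_\nu=a_h\circ b_\nu\circ a_h^{-1}
\]
are diffeomorphisms for the standard structure.

\emph{Step 3.} If $x$ is within $\rho$ of $C\cup(\rn\setminus D_1)$, then $y=a_h^{-1}(x)$ is fixed by $H_k$, $\Lambda_\nu$ and $H_h$. This proves (i). The maps $a_h$ and $H_h$ range over compact sets of homeomorphisms, and $\Lambda_\nu\to\id$ uniformly. This proves (ii).

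If $x$ is within $\rho$ of $D_{1/2}$, then $H_k(y)=f^{-1}(k'(y))$ lies in $E\cap D_{0.6}$. By \eqref{Hinv} we get $b_\nu(y)=h'^{-1}(k'(y))$. Hence
\[
h_\nu\circ\theta_\nu=k'\circ a_h^{-1}\quad\text{on the $\rho$-neighbourhood of } D_{1/2}.
\]
Only finitely many smooth embeddings $k'$ occur here. Together with (i), this gives (iii).
\end{proof}

\begin{definition}
Let $\Omega\subset\rn$ be open, $Z\subset\Omega$ relatively closed, and $h:\Omega\to\rn$ an embedding.
\begin{itemize}
\item[(i)] We call $h$ \emph{admissible} (for $Z$) if the following holds for each compact $K\subset\Omega$:
\begin{itemize}
\item[(a)] $|h(x)-h(z)|\sim|x-z|$ for $x\in K$ and $z\in K\cap Z$;
\item[(b)] for sequences $x_\nu\in K\setminus Z$ and $y_\nu\in K$, we have $|x_\nu-y_\nu|=o(\delta_Z(x_\nu))$ if, and only if, $|h(x_\nu)-h(y_\nu)|=o(\delta_Z(x_\nu))$.
\end{itemize}
\item[(ii)] We call $h$ \emph{tame} at $x_0\in\Omega$ if $x_0$ has a neighbourhood $N$ such that $h$ is a smooth embedding on $N\setminus Z$ and satisfies there
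\begin{equation}\label{tame}
|D^\alpha h|\le c_\alpha\,\delta_Z^{1-|\alpha|}\quad(|\alpha|\ge1),\qquad|(Dh)^{-1}|\le c.
\end{equation}
It is tame on a set if it is tame at each of its points.
\end{itemize}
\end{definition}

\begin{remark}\label{pseudo}
Admissibility is a local property, and locally bi-Lipschitz embeddings have it. By (a), $\delta_{h(Z)}\circ h\sim\delta_Z$ on compact sets. Hence inverses and compositions of admissible maps are admissible for the corresponding sets. By the chain rule the same is true for admissible tame maps.

An admissible map which is tame on $\Omega$ is locally Lipschitz. For $|x-y|<\delta_Z(x)/2$ integrate \eqref{tame} along the segment. Otherwise use (a) twice, with a point of $Z$ nearest to $x$.
\end{remark}

\begin{proposition}\label{taming}
Let $h:\Omega\to\rn$ be admissible and a smooth embedding on $\Omega\setminus Z$. Let $C\subset\Omega$ be relatively closed, let $D\subset\Omega$ be compact, and suppose that $h$ is tame on $C$. Then there is an admissible homeomorphism $\theta$ of $\Omega$ such that
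\begin{itemize}
\item[\textup{(i)}] $\theta$ is the identity on $Z$ and outside a compact subset of $\Omega\setminus C$, and it is a diffeomorphism of $\Omega\setminus Z$;
\item[\textup{(ii)}] $h\circ\theta$ is tame on $C\cup D$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1.} Choose compact neighbourhoods $D'$ of $D$, $K$ of $D'$, and $C'$ of $C\cap K$, all in $\Omega$, such that $h$ is tame on $C'$. Then \eqref{tame} holds with uniform constants near $C'$.

Let $0<\lambda\le1/(20\sqrt n)$, and let $\mathcal W$ be the family of maximal dyadic cubes with $\ell(Q)\le\lambda\min_Q\delta_Z$. These cubes cover $\Omega\setminus Z$, and
\begin{equation}\label{whitneycube}
\tfrac12\ell(Q)\le\lambda\,\delta_Z\le3\ell(Q)\quad\text{on }10Q.
\end{equation}
We fix $\lambda$ so small that $10Q\subset K\setminus Z$ if $Q$ meets $D'$, and that \eqref{tame} holds on $2Q$, with uniform constants, if $Q$ meets $C'$. By \eqref{whitneycube}, the cubes meeting $D'$ can be coloured with finitely many colours so that the cubes $4Q$ of one colour are disjoint. Let $\mathcal W_m$ consist of the cubes meeting $C'$ and of the cubes of the first $m$ colours.

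\emph{Step 2.} Starting from $h_0=h$, we construct admissible maps $h_m=h_{m-1}\circ\theta_m$ which are smooth embeddings off $Z$. They will satisfy \eqref{tame} with uniform constants on all cubes $(1+\gamma_m)Q'$, $Q'\in\mathcal W_m$, for some $\gamma_m>0$.

Let $h_m$ be given. For $Q$ of colour $m+1$, with centre $x_Q$, put
\[
h_Q(v)=\frac{h_m(x_Q+\ell(Q)v)-h_m(x_Q)}{\ell(Q)},\qquad v\in\inn D_2 .
\]
By (b) and \eqref{whitneycube}, these maps are equicontinuous and their limits are injective. So they form a normal family. Let $C_Q\subset D_{3/2}$ be the set corresponding to $3Q\cap\bigcup\mathcal W_m$ in the variable $v$. By \eqref{whitneycube} only finitely many different sets $C_Q$ occur. The maps $h_Q$ with a given $C_Q$ are uniformly smooth near it, by the induction hypothesis. Lemma~\ref{local}, applied to each of these finitely many families, gives diffeomorphisms $\theta_Q$. Let $\theta_{m+1}$ be the rescaled $\theta_Q$ on each $2Q$, and the identity elsewhere.

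The map $\theta_{m+1}$ preserves each $2Q$, so it moves a point $x$ by at most $\delta_Z(x)/5$. It is therefore a homeomorphism satisfying (a), and it is a diffeomorphism off $Z$. It satisfies (b) by Lemma~\ref{local}(ii). By Lemma~\ref{local}(i) it is the identity on $(1+\gamma)Q'$ for all $Q'\in\mathcal W_m$ and some $\gamma>0$, so the earlier estimates persist. Lemma~\ref{local}(iii) gives the estimates near the cubes of colour $m+1$.

After the last colour, the composition $\theta$ of the $\theta_m$ is the identity on $C'$ and outside $K$, and $h\circ\theta$ satisfies \eqref{tame} on $D'\setminus Z$.
\end{proof}

\begin{theorem}\label{atlas}
Let $M$ be a closed non-smoothable manifold of dimension $n\ge5$. Then there are a closed set $Z\subset M$ and a finite atlas $(\psi_i)$ such that $\codim\psi_i(Z)\ge\kappa(M)$ for all $i$, and every transition map $\psi_i\circ\psi_l^{-1}$ is locally bi-Lipschitz and tame with respect to $\psi_l(Z)$.
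\end{theorem}

\begin{proof}
Put $m=\kappa(M)\le n-1$. By Theorem~\ref{sullivan} there are a metric on $M$ and bi-Lipschitz charts $\phi_1,\dots,\phi_I$ onto $B(4)$ such that the interiors of the sets $K_i=\phi_i^{-1}(\overline{B(1)})$ cover $M$. While working in one chart we identify its domain with $B(4)$.

\emph{Step 1.} We find a closed set $Y$ with $\codim Y\ge m+\frac12$ such that $M\setminus Y$ is smoothable. Take a finite complex $L$ and maps $f_0:M\to L$ and $u:L\to M$ with $u\circ f_0\simeq\id$. Starting from $Y_0=\emptyset$, we construct closed sets $Y_i$ with $\codim Y_i\ge m+\frac12$ and maps $f_i:M\setminus Y_i\to L$. Each $f_i$ is homotopic to the restriction of $f_0$, and it maps $O_i\setminus Y_i$ into $L^{(m)}$ for some neighbourhood $O_i$ of $K_1\cup\dots\cup K_i$.

Let $Y_{i-1}$ and $f_{i-1}$ be given, and let $O'\subset O_{i-1}$ be a compact neighbourhood of $K_1\cup\dots\cup K_{i-1}$. In the $i$-th chart apply Lemma~\ref{skeleton} to $Y_{i-1}\cap\overline{B(3)}$, with $b=m+1$. Put $S=T^{(n-m-1)}$ and $Y_i=Y_{i-1}\cup(S\cap\overline{B(3)})$. Let $\Pi$ be the subcomplex generated by the simplices meeting $\overline{B(2)}$, and let $\Pi_0$ be generated by the simplices of $\Pi$ meeting $O'$. For small mesh we have $\Pi\subset B(3)$ and $\Pi_0\subset O_{i-1}$.

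By Remark~\ref{dual}, the pair $(\Pi\setminus S,\Pi_0\setminus S)$ deformation retracts onto the pair $(\Pi^*,\Pi_0^*)$, of dimension at most $m$. The pair $(L,L^{(m)})$ is $m$-connected, so $f_{i-1}|_{\Pi^*}$ can be deformed into $L^{(m)}$ rel $\Pi_0^*$. Together this gives a homotopy $F_t:\Pi\setminus S\to L$ from $f_{i-1}$ to a map into $L^{(m)}$, during which $\Pi_0\setminus S$ stays in $L^{(m)}$. Let $\chi:M\to[0,1]$ be continuous, supported in $B(2)$ and equal to $1$ near $K_i$. Put $f_i(x)=F_{\chi(x)}(x)$ in $B(2)\setminus Y_i$, and $f_i=f_{i-1}$ elsewhere. This completes the induction.

Let $Y=Y_I$. On $M\setminus Y$ we have $t_M\simeq t_M\circ u\circ f_I$, and $t_M\circ u$ lifts on $L^{(m)}$ by Definition~\ref{kappa}. By Theorem~\ref{ks}(i), $M\setminus Y$ has a smooth structure $\Sigma$.

\emph{Step 2.} We enlarge $Y$ so that $\Sigma$ becomes standard in each chart. In the $i$-th chart, the open set $X=B(3)\setminus Y$ is $(m-1)$-connected. Indeed, a piecewise linear map of a sphere of dimension at most $m-1$ into $X$ extends to a piecewise linear map of a ball into $B(3)$. Its image $E$ is a compact polyhedron of dimension at most $m$. The set of differences $y-e$, with $y\in Y\cap B(3)$ and $e\in E$, can be covered by $cr^{-(n-1/2)}$ balls of radius $r$, so it has measure zero. Hence arbitrarily small translates of $E$ avoid $Y$.

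Apply Lemma~\ref{skeleton} to $Y\cap\overline{B(3)}$, now with $b=m$, and put $S_i=T^{(n-m)}\cap\overline{B(3)}$. The set $Z=Y\cup S_1\cup\dots\cup S_I\subset M$ is closed, and $\codim Z\ge m$. By Remark~\ref{dual}, the inclusion $B(2)\setminus Z\to X$ factors up to homotopy through a complex of dimension at most $m-1$. It is therefore null-homotopic. Consequently the map $X\to\TO$ which compares $\Sigma$ with the standard structure of the chart is null-homotopic on $B(2)\setminus Z$. By Theorem~\ref{ks}(i),(ii) there is a homeomorphism $\Lambda_i$ of $B(2)\setminus Z$ which is a diffeomorphism from $\Sigma$ to the standard structure and satisfies
\begin{equation}\label{major}
|\Lambda_i(x)-x|\le\tfrac14\,\delta_{Z\cap B(2)}(x)^2 .
\end{equation}

Extended by the identity on $Z$, it is an admissible homeomorphism of $B(2)$. Condition (a) is immediate from \eqref{major}. Condition (b) follows from \eqref{major} for sequences with $\delta_Z(x_\nu)\to0$, and from uniform continuity for sequences with $\delta_Z(x_\nu)$ bounded below.

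Put $U_i=\phi_i^{-1}(B(2))$ and $\psi_i=\Lambda_i\circ\phi_i$ on $U_i$. These charts have the following property:
\begin{equation}\label{keep}
\parbox{0.8\textwidth}{$\psi_i=\phi_i$ on $Z\cap U_i$, and all transition maps are admissible and are smooth embeddings off $Z$.}
\end{equation}

\emph{Step 3.} Call two charts \emph{compatible} at a point if their transition map is tame there. This is an open condition on the point. By Remark~\ref{pseudo} it is a symmetric and transitive relation. We modify the charts, keeping \eqref{keep}, until $\psi_i$ and $\psi_l$ are compatible on $K_i\cap K_l$ for all $i,l$.

Let $l<i$. Suppose that this has been achieved among $\psi_1,\dots,\psi_{i-1}$, and for the pairs $\psi_i,\psi_j$ with $j<l$. By openness, the set $D=K_i\cap K_l$ has an open neighbourhood $\Omega\subset U_i\cap U_l$ such that $\psi_l$ and $\psi_j$ are compatible on $\Omega\cap K_j$ for all $j<l$. By transitivity, $\psi_i$ and $\psi_l$ are compatible on
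\[
C=\Omega\cap K_i\cap(K_1\cup\dots\cup K_{l-1}).
\]
Apply Proposition~\ref{taming} to $\psi_i\circ\psi_l^{-1}$ and to the images of $\Omega$, $C$, $D$ under $\psi_l$. Replace $\psi_i$ on $\Omega$ by $\psi_i\circ\psi_l^{-1}\circ\theta\circ\psi_l$. The new chart is compatible with $\psi_l$ on $D$. It differs from the old one only in a compact subset of $\Omega\setminus C$, so nothing has changed near $K_i\cap K_j$ for $j<l$.

After finitely many steps we restrict $\psi_i$ to $\inn K_i$. The transition maps are now tame everywhere, and by Remark~\ref{pseudo} they are locally bi-Lipschitz. Finally, $\psi_i(Z)\subset\phi_i(Z)$ has codimension at least $m$.
\end{proof}

\section{Smoothing of flat atlases}\label{smoothing}

For a map $h$ defined on $B(x,r)\subset\rn$ we put
\[
\beta_h(x,r)=\frac1r\,\inf_{P\text{ affine}}\ \sup_{B(x,r)}|h-P| .
\]

\begin{definition}
A map $h:\Omega\to\rn$ is \emph{$k$-flat} if, for every compact $K\subset\Omega$ and every $\ve>0$,
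\[
\big|\{x\in K:\beta_h(x,r)>\ve\}\big|=o(r^k)\qquad\text{as } r\to0 .
\]
\end{definition}

\begin{theorem}\label{flat}
Let $M$ be a closed manifold of dimension $n\ge4$ with a Lipschitz atlas whose transition maps are $k$-flat, where $k\in\{1,\dots,n-1\}$.
\begin{itemize}
\item[\textup{(i)}] If $k=n-1$, then $M$ is smoothable.
\item[\textup{(ii)}] If $n\ge5$, then $\kappa(M)\ge k+1$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix a metric as in Theorem~\ref{sullivan}. Choose bi-Lipschitz charts $\phi_i:U_i\to\rn$, $1\le i\le I$, which are restrictions of given charts defined near $\overline{U_i}$. Choose compact sets $K_i\subset U_i$ whose interiors cover $M$.

\emph{Step 1.} We select the scales. If $\beta_h(x,t)>\ve$, then $\beta_h(y,2t)>\ve/2$ for all $y\in B(x,t)$. Hence, for fixed $\nu\in\mathbb N$ and a transition map $h$, an $r$-separated set of points with $\beta_h(x,\nu r)>\nu^{-2}$ in a given compact set has $o(r^{k-n})$ elements as $r\to0$. We can therefore choose $r_\nu>0$ with $\nu r_\nu\to0$ and sets $G_\nu\subset M$ such that
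\begin{gather}
\beta_{\phi_i\circ\phi_l^{-1}}(\phi_l(x),\nu r_\nu)\le\nu^{-2}\quad\text{for all $i,l$ and all } x\in G_\nu\cap U_i\cap U_l,\label{good}\\
M\setminus G_\nu\ \text{ is covered by at most }\ \nu^{-1}r_\nu^{k-n}\ \text{ open balls of radius } r_\nu.\label{bad}
\end{gather}

\emph{Step 2.} We show that, for large $\nu$, there are charts $\psi_i^\nu$ on $U_i$ and an open set $O_\nu\supset G_\nu$ such that
\begin{equation}\label{smoothO}
\psi_i^\nu\circ(\psi_l^\nu)^{-1}\ \text{ is smooth on }\ \psi_l^\nu(O_\nu\cap\inn K_i\cap\inn K_l)\quad\text{for all } i,l.
\end{equation}

\emph{Substep 2.1.} A \emph{perturbation} $\psi_i$ of $\phi_i$ is a sequence of homeomorphisms $\psi_i^\nu:U_i\to\phi_i(U_i)$ with $\sup|\psi_i^\nu-\phi_i|=o(r_\nu)$. Given two perturbations $\psi_i,\psi_l$, write
\[
h=\phi_i\circ\phi_l^{-1},\qquad h_\nu=\psi_i^\nu\circ(\psi_l^\nu)^{-1}.
\]
Then $h_\nu=h+o(r_\nu)$ and $h_\nu^{-1}=h^{-1}+o(r_\nu)$, uniformly on compact sets.

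We call $\psi_i$ and $\psi_l$ \emph{compatible} at $x_0\in U_i\cap U_l$ if $x_0$ has a neighbourhood $N$ with the following property. For each $R>0$, the maps $h_\nu$ are eventually smooth on all the balls $B(\phi_l(x),Rr_\nu)$, $x\in N\cap G_\nu$, and the oscillation of $Dh_\nu$ on these balls tends to $0$ uniformly in $x$. Since $h$ is bi-Lipschitz, $Dh_\nu$ and its inverse are then uniformly bounded on these balls for large $\nu$. Hence compatibility is a symmetric and transitive relation, and it is an open condition on $x_0$.

\emph{Substep 2.2.} Let $\Omega\subset U_i\cap U_l$ be open, $C\subset\Omega$ relatively closed and $D\subset\Omega$ compact. Let $\psi_i$ and $\psi_l$ be compatible on $C$. We claim that $\psi_i$ can be changed, in a compact subset of $\Omega\setminus C$ independent of $\nu$, to a perturbation which is compatible with $\psi_l$ on $C\cup D$.

We identify $U_l$ with $\phi_l(U_l)$. Choose compact neighbourhoods $D'$ of $D$, $K$ of $D'$, and $C'$ of $C\cap K$ in $\Omega$, and a function $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$. We require that $\chi=1$ near $C'$ and that $\psi_i,\psi_l$ are compatible on $\supp\chi$. Let $\omega_r$ be an even mollifier supported in $B(r)$. Near $K$ put
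\[
g_\nu=\chi h_\nu+(1-\chi)\,(h*\omega_{r_\nu}).
\]

Fix $R>0$ and $x\in G_\nu\cap D'$. By \eqref{good} there is an affine map $P$ with $|h-P|\le2r_\nu/\nu$ on $B(x,\nu r_\nu)$. As $h$ is bi-Lipschitz, $DP$ and its inverse are uniformly bounded for large $\nu$. On $B(x,Rr_\nu)$, the function $h*\omega_{r_\nu}-P=(h-P)*\omega_{r_\nu}$ is $o(r_\nu)$, and its derivative is $o(1)$. If this ball meets $\supp\chi$, the same is true for $h_\nu-P$, by compatibility. Thus $g_\nu$ is eventually smooth on $B(x,Rr_\nu)$, and
\begin{equation}\label{gnu}
g_\nu-h=o(r_\nu),\qquad Dg_\nu-DP=o(1)
\end{equation}
there, uniformly in $x$. By a diagonal choice, these statements hold on the balls $B(x,(R_\nu+2)r_\nu)$ for some $R_\nu\to\infty$ with $R_\nu\le\nu$.

Let $X_\nu$ be the union of the balls $B(x,R_\nu r_\nu)$, $x\in G_\nu\cap D'$, and let $X_\nu'$ be its $r_\nu$-neighbourhood. For large $\nu$, the map $g_\nu$ is injective on $X_\nu'$. Indeed, by the first part of \eqref{gnu}, two points with the same image have distance $o(r_\nu)$. They then lie in one of the larger balls, on which $g_\nu$ is injective by the second part of \eqref{gnu}. Hence $e_\nu=h_\nu^{-1}\circ g_\nu$ is an embedding of $X_\nu'$ with $e_\nu=\id+o(r_\nu)$, and it is the identity where $\chi=1$.

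Lemma~\ref{uek} gives homeomorphisms $\theta_\nu=\id+o(r_\nu)$ which equal $e_\nu$ on $X_\nu$ and are the identity on $C'$ and outside $X_\nu'$. For large $\nu$ we replace $\psi_i^\nu$ by $\psi_i^\nu\circ(\psi_l^\nu)^{-1}\circ\theta_\nu\circ\psi_l^\nu$. The new transition map is $h_\nu\circ\theta_\nu$, and it equals $g_\nu$ on $X_\nu$. By \eqref{gnu} the claim follows.

\emph{Substep 2.3.} We start from $\psi_i^\nu=\phi_i$ and run the induction in Step~3 of the proof of Theorem~\ref{atlas}, with Substep~2.2 in place of Proposition~\ref{taming}. Apart from that proposition, the induction used only that compatibility is open, symmetric and transitive. We obtain perturbations such that $\psi_i$ and $\psi_l$ are compatible on $K_i\cap K_l$ for all $i,l$.

Let $O_\nu$ be the set of all $x\in M$ such that $\psi_i^\nu\circ(\psi_l^\nu)^{-1}$ is smooth near $\psi_l^\nu(x)$ whenever $x\in K_i\cap K_l$. This set is open. By compactness of the $K_i\cap K_l$, it contains $G_\nu$ for large $\nu$. This proves \eqref{smoothO}.

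\emph{Step 3.} We prove (i). By \eqref{bad}, the set $M\setminus O_\nu$ is covered by at most $(\nu r_\nu)^{-1}$ balls of radius $r_\nu$. Group together the balls which are joined by chains of intersecting balls. This gives pairwise disjoint open sets $V$ of diameter at most $2/\nu$ which cover $M\setminus O_\nu$. For large $\nu$, each $V$ lies in some $\inn K_{i(V)}$.

Consider the charts $\psi^\nu_{i(V)}|_V$ together with the charts $\psi_i^\nu|_{O_\nu\cap\inn K_i}$. They cover $M$, and the overlap of any two different ones lies in $O_\nu$. By \eqref{smoothO} they form a smooth atlas.

\emph{Step 4.} We prove (ii). Let $u:L\to M$ be a map from a finite complex of dimension at most $k+1$. After a homotopy and a subdivision, $u$ is Lipschitz and maps each simplex into some $\inn K_i$.

Let $\chi_i$ be a Lipschitz function with compact support in $U_i$ which equals $1$ near $K_i$. For $a_i\in B(\ve)$, let $T^i_{a_i}$ be $\phi_i^{-1}\circ(\phi_i+\chi_ia_i)$ on $U_i$ and the identity elsewhere. Put $T_a=T^I_{a_I}\circ\dots\circ T^1_{a_1}$. We fix $\ve$ so small that the following holds:
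\begin{itemize}
\item the $T^i_{a_i}$ are uniformly bi-Lipschitz homeomorphisms of $M$;
\item $T_a\circ u$ still maps each simplex into some $\inn K_i$;
\item for $x\in K_i$ and fixed $a_j$, $j\ne i$, the map $a_i\mapsto T_a(x)$ is bi-Lipschitz with a uniform constant.
\end{itemize}

Choose $a$ uniformly at random in $B(\ve)^I$. By the last property, for any $x\in M$ the point $T_a(x)$ lies in a given ball of radius $t$ with probability at most $ct^n$. The set $u(L^{(k)})$ is covered by $cr_\nu^{-k}$ balls of radius $r_\nu$. By \eqref{bad}, the probability that $T_a(u(L^{(k)}))$ meets $M\setminus G_\nu$ is at most
\[
c\,r_\nu^{-k}\cdot\nu^{-1}r_\nu^{k-n}\cdot r_\nu^n=c/\nu .
\]
Since $T_a\circ u\simeq u$, we may assume that $u(L^{(k)})\subset O_\nu$ for some large $\nu$.

By \eqref{smoothO}, the charts $\psi_i^\nu$ define a smooth structure on $O_\nu$. It gives a lift of $t_M$ over $O_\nu$, and so a lift of $t_M\circ u$ over $L^{(k)}$. Let $\Delta$ be a $(k+1)$-simplex with $u(\Delta)\subset\inn K_i$. The smooth structure on $O_\nu\cap\inn K_i$ extends to $\inn K_i$, by means of the chart $\psi_i^\nu$. By the naturality in Theorem~\ref{ks}(i), our lift on $\partial\Delta$ is vertically homotopic to one that extends over $\Delta$. Hence it extends itself, and $t_M\circ u$ lifts on $L$.
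\end{proof}

\section{Sharp regularity and limiting cases}\label{sharp}

Throughout this section $s>1$, $0<p<\infty$ and $0<q\le\infty$. Two lemmas connect the preceding results with the function spaces.

\begin{lemma}\label{tame-B}
Let $h:\Omega\to\rn$ be locally Lipschitz and tame with respect to a relatively closed set $Z\subset\Omega$ with $\codim Z\ge m$. Let $f=\zeta h$ with $\zeta\in C_c^\infty(\Omega)$. Then $f\in B^{1+m/p}_{p,\infty}$. Moreover, for all cubes $Q$ with $2^{-j}\le\ell(Q)\le1$,
\begin{equation}\label{cube}
\int_Q|\varphi_j*f|^p\,dx\le c\,2^{-j(p+m)}\ell(Q)^{n-m}.
\end{equation}
\end{lemma}

\begin{proof}
Let $K\subset\Omega$ be a compact neighbourhood of $\supp\zeta$, and put $\delta=\delta_{Z\cap K}$. Then $f$ is Lipschitz, and $|D^\alpha f|\le c_\alpha\delta^{1-|\alpha|}$ off $Z\cap K$ for $|\alpha|\ge1$. If $\delta(x)>0$ and $P$ is the Taylor polynomial of $f$ at $x$ of degree $N\ge1$, then
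\[
|f(y)-P(y)|\le c\,\delta(x)^{-N}|x-y|^{N+1}\qquad\text{for all } y\in\rn .
\]
For $|x-y|<\delta(x)/2$ this is Taylor's formula. For the other $y$ it follows from the Lipschitz bound and the bounds for the coefficients of $P$.

For $j\ge1$ all moments of $\varphi_j$ vanish. We use the last estimate if $2^j\delta(x)\ge1$, and the Lipschitz bound otherwise. This gives
\[
|\varphi_j*f(x)|\le c_N\,2^{-j}\,(1+2^j\delta(x))^{-N}.
\]
The hypothesis on $Z$ implies
\begin{equation}\label{tube}
|\{x\in Q:\delta(x)<t\}|\le c\,t^m\ell(Q)^{n-m}\qquad\text{for } t>0,\ \ell(Q)\le1 .
\end{equation}
Summing over the layers $\delta\sim2^{i-j}$, $i\ge0$, with $Np>m$, we obtain \eqref{cube}. The case $j=0$ is trivial.

At distance at least $1$ from $K$ we have $|\varphi_j*f(x)|\le c_N2^{-jN}(1+|x|)^{-N}$. Together with \eqref{cube} for finitely many unit cubes, this yields $\|\varphi_j*f\|_p\le c\,2^{-j(1+m/p)}$.
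\end{proof}

\begin{lemma}\label{B-flat}
Let $k\in\mathbb N$, and let $f$ be a compactly supported Lipschitz map with components in $A^s_{p,q}$. Suppose that $(s-1)p>k$, or that $(s-1)p=k$ and $A^s_{p,q}$ is not $B^s_{p,\infty}$. Then $f$ is $k$-flat. The same holds for $W^{s,p}$ if $1\le p<\infty$ and $(s-1)p\ge k$.
\end{lemma}

\begin{proof}
If $(s-1)p>k$, the space embeds into $B^{1+k/p}_{p,1}$. So we may assume $s=1+k/p$. The Lipschitz condition gives $\|f-\Phi_i*f\|_\infty\le c2^{-i}$ and $\|D^2\Phi_i*f\|_\infty\le c2^i$. For $j>\mu\ge1$ we write
\[
f=\Phi_{j-\mu}*f+\sum_{j-\mu<i\le j+\mu}\varphi_i*f+(f-\Phi_{j+\mu}*f)
\]
and obtain
\[
\beta_f(x,2^{-j})\le c\,2^{-\mu}+c_\mu\sum_{|i-j|\le\mu}2^i\varphi_i^*f(x).
\]
Given $\ve$, we fix $\mu$ with $c2^{-\mu}<\ve/2$. Dyadic radii suffice in the definition of flatness. So it remains to show that, for each $\eta>0$,
\begin{equation}\label{level}
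2^{ik}\,\big|\{x:2^i\varphi_i^*f(x)>\eta\}\big|\to0\qquad\text{as } i\to\infty .
\end{equation}

The left-hand side is at most $\eta^{-p}\|2^{is}\varphi_i^*f\|_p^p$. By Remark~\ref{peetre} this tends to $0$ for $f\in B^s_{p,q}$ with $q<\infty$. By density of the Schwartz functions it also tends to $0$ for $f\in W^{s,p}$. If $f\in F^s_{p,q}$, then $g=\sup_i2^{is}\varphi_i^*f\in L_p$. The set in \eqref{level} is contained in $\{g>\eta2^{ik/p}\}$, whose measure is $o(2^{-ik})$.
\end{proof}

\begin{theorem}\label{main}
Let $M$ be a closed topological manifold of dimension $n\ge5$.
\begin{itemize}
\item[\textup{(i)}] $M$ has an atlas of class $A^s_{p,q}$ if, and only if,
\begin{align}
&(s-1)p<\kappa(M),\label{c1}\\
\text{or}\qquad&(s-1)p=\kappa(M),\quad A=B\quad\text{and}\quad q=\infty.\label{c2}
\end{align}
\item[\textup{(ii)}] Let $1\le p<\infty$. Then $M$ has an atlas of class $W^{s,p}$ if, and only if, \eqref{c1} holds.
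\end{itemize}
A single atlas belongs to all the classes permitted by \textup{(i)} and \textup{(ii)}.
\end{theorem}

\begin{proof}
For smoothable $M$ there is nothing to prove. So let $m=\kappa(M)\le n-1$.

\emph{Step 1.} We prove the sufficiency. By Lemma~\ref{tame-B}, the atlas of Theorem~\ref{atlas} is of class $B^{1+m/p}_{p,\infty}$ for every $p$. The embeddings in Remark~\ref{peetre} give the other classes.

\emph{Step 2.} We prove the necessity. Suppose that $M$ has an atlas of a class excluded by (i) or (ii). Lemma~\ref{B-flat}, applied to the maps $\zeta h$, shows that its transition maps $h$ are $m$-flat. Theorem~\ref{flat}(ii) then gives $\kappa(M)\ge m+1$, a contradiction.
\end{proof}

\begin{theorem}\label{whitney}
A closed manifold of dimension $n\ge4$ is smoothable if it has an atlas of one of the following classes:
\begin{itemize}
\item[\textup{(i)}] $W^{s,p}$ (with $p\ge1$), $F^s_{p,q}$, or $B^s_{p,q}$ with $q<\infty$, where $(s-1)p\ge n-1$;
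\item[\textup{(ii)}] $B^s_{p,\infty}$, where $(s-1)p>n-1$.
\end{itemize}
For $n=10$ and for $n=8,12,16,\dots$, the statement is false for every other class $W^{s,p}$ or $A^s_{p,q}$.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{B-flat} with $k=n-1$ and Theorem~\ref{flat}(i).

In the listed dimensions there are closed non-smoothable manifolds which are smoothable away from one point: Kervaire's manifold \cite{Ker} for $n=10$, and the $E_8$-plumbing with a cone attached to its boundary for $n=4j\ge8$, cf.\ \cite{KM}. A map from a complex of dimension $n-1$ can be pushed off a point. Hence $\kappa(M)=n-1$ for these manifolds, and Theorem~\ref{main} applies.
\end{proof}

\begin{remark}\label{four}
For $n=4$, Theorem~\ref{whitney} shows that atlases of the classes (i) and (ii) exist exactly on the smoothable manifolds. We do not settle the remaining parameters in this dimension. There the existence of a Lipschitz atlas is already a restriction, by the work of Donaldson and Sullivan \cite{DS}. Note also that Theorem~\ref{whitney} asserts only the existence of a smooth structure, and not its compatibility with the given atlas.
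\end{remark}

Next we determine which critical values occur.

\begin{corollary}\label{values}
The finite values of $\kappa(M)$ on closed manifolds of dimension at least $5$ are exactly $3$ and the integers $j\ge7$ with $\Theta_j\ne0$. In particular, such a manifold always has an atlas of class $W^{s,p}$ for $(s-1)p<3$, and it has one for $(s-1)p<7$ if it has a PL structure.
\end{corollary}

\begin{proof}
By Lemma~\ref{kappa-lemma} and Theorem~\ref{ks}(iii) no other value can occur. The value $3$ is attained by the manifolds without PL structure \cite{KS}.

Let $j\ge7$ and $\Theta_j\ne0$. We use the exact sequence
\[
0\to\pi_{j+1}(\BO)\to\pi_{j+1}(\mathrm{BPL})\to\Theta_j\to0,
\]
see \cite{Bru}, and the isomorphism $\pi_{j+1}(\mathrm{BPL})\cong\pi_{j+1}(\BT)$. They provide a topological $\mathbb R^r$-bundle $\xi$ over $S^{j+1}$, with a zero section and $r>j$, whose stable class does not lift. Let $M$ be its fibrewise one-point compactification. This closed manifold is $j$-connected, so $\kappa(M)\ge j$. On the zero section, $t_M$ classifies $\xi$, so $\kappa(M)\le j$.
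\end{proof}

\begin{remark}
For closed manifolds, this answers Gong's question \cite{Gon}: every $p\in[1,2)$ has the required property. (Manifolds of dimension at most three are smoothable.) The restriction $p<2$ in \cite{Gon} comes from reading the theorem of \cite{HK} as a statement about atlases of class $W^{2,2}$. That theorem assumes a cotangent structure, which includes a Lipschitz vector bundle. An atlas does not provide such a bundle, and by Corollary~\ref{values} an atlas of class $W^{2,2}$ alone does not imply smoothability. Kervaire's manifold, for instance, has an atlas of class $W^{2,p}$ exactly for $p<9$.
\end{remark}

We now turn to the definition of Sobolev spaces on $M$.

\begin{corollary}\label{spaces}
Let $M$ be closed, $n\ge5$, $1<p<\infty$, and let $l\ge2$ be an integer. Then $M$ has a Lipschitz atlas whose transition maps preserve $W^{l,p}_{\rm loc}$ under composition if, and only if, $(l-1)p<\kappa(M)$.
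\end{corollary}

\begin{proof}
Composition with the coordinate functions shows that such an atlas is of class $W^{l,p}$. So the condition is necessary by Theorem~\ref{main}.

Conversely, we may assume that $m=\kappa(M)<\infty$. Let $h$ be a transition map from Theorem~\ref{atlas}, with singular set $Z$. Let $v$ be smooth and supported in a fixed compact subset $K$ of the image of $h$, and put $\delta=\delta_{h(Z)}$. Off $Z$ the chain rule gives
\[
|D^\alpha(v\circ h)|\le c\sum_{j=1}^l\big(\delta^{j-l}|D^jv|\big)\circ h,\qquad1\le|\alpha|\le l.
\]
Let $1\le t\le l-1$ be an integer, and choose $u>p$ with $tu<m$. By \eqref{tube}, the function $w=\delta^{-t}\mathbf 1_K$ satisfies $\int_Qw^u\,dx\le c\,\ell(Q)^{n-tu}$ for all cubes $Q$. Under this condition the Fefferman--Phong inequality $\|wg\|_p\le c\|D^tg\|_p$ holds for $g\in C_c^\infty(\rn)$, see \cite[Theorem~1]{SW}.

Hence the $W^{l,p}$-norm of $v\circ h$ off $Z$ is at most $c\|v\|_{W^{l,p}}$. The set $Z$ has zero $(n-1)$-dimensional Hausdorff measure, so it is removable for $W^{l,p}$. Approximation and localisation finish the proof.
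\end{proof}

Finally, we consider the Besov-type and Triebel--Lizorkin-type spaces $A^{s,\tau}_{p,q}$, $\tau\ge0$, of \cite{YSY}. Their quasi-norm is the supremum, over all dyadic cubes $Q$, of $|Q|^{-\tau}$ times the $\ell_q(L_p(Q))$ or $L_p(Q;\ell_q)$ quasi-norm of the terms $2^{js}\varphi_j*f$ with $2^{-j}\le\ell(Q)$. It turns out that $\tau$ has no influence until the space embeds into $C^1$.

\begin{corollary}
Let $M$ be closed and non-smoothable, $n\ge5$ and $\tau\ge0$. Then $M$ has an atlas of class $A^{s,\tau}_{p,q}$ if, and only if, $s-1\le n(\frac1p-\tau)$ and one of \eqref{c1}, \eqref{c2} holds.
\end{corollary}

\begin{proof}
If $s-1>n(\frac1p-\tau)$, then $A^{s,\tau}_{p,q}\subset B^{s+n(\tau-1/p)}_{\infty,\infty}\subset C^1$ by \cite[Proposition~2.6]{YSY}, and Whitney's theorem excludes such an atlas. On a ball $\Omega$ we have $A^{s,\tau}_{p,q}(\Omega)\subset A^s_{p,q}(\Omega)$, by the monotonicity in $\tau$ proved in \cite[Section~3]{GHS}. So \eqref{c1} or \eqref{c2} is necessary by Theorem~\ref{main}.

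For the sufficiency we take the atlas of Theorem~\ref{atlas} and $f=\zeta h$ as before. By \eqref{cube}, a cube with $\ell(Q)\le1$ contributes at most $c\,\ell(Q)^{n(1/p-\tau)-(s-1)}\le c$ to the $B^{s,\tau}_{p,q}$ quasi-norm of $f$. Larger cubes contribute at most $\|f\|_{B^s_{p,q}}$. The $F$-case follows from the embedding $B^{s,\tau}_{p,\min\{p,q\}}\subset F^{s,\tau}_{p,q}$, see \cite[Proposition~2.1]{YSY}.
\end{proof}

\end{document}
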